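\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\om}{\omega}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Bg}{\operatorname{Big}}

\begin{document}

\title{The Monadic Theory of Well Orders\\ in Models of Set Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the monadic second order theory of the class of well orders is undecidable as soon as $2^\nu=\nu^+$ holds for one infinite cardinal $\nu$ such that $\nu^{\beth_\om}=\nu$. In particular it is undecidable under the singular cardinal hypothesis.

It follows in {\bf ZFC} that this theory can be decidable only if there is an inner model with a measurable cardinal. So B\"uchi's decidability theorem cannot be extended to all ordinals in any model without inner models for large cardinals.

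Under the generalized continuum hypothesis, the theory of the single ordinal $\om_\om$ is already undecidable.
\end{abstract}

\section{Introduction}

B\"uchi introduced automata on infinite words to decide the monadic second order theory of $(\om,<)$ \cite{Bu62}. He then let automata run through transfinite words, and obtained the decidability of the monadic theory of the countable ordinals, of $\om_1$, and of the ordinals below $\om_2$ \cite{BS73}. The natural end point of this program is the following problem: \emph{is the monadic theory of the class of all well orders decidable?}

Questions on infinite computations may depend on the model of set theory. Finkel showed that this happens even for words of length $\om$: the usual axiomatic system {\bf ZFC} does not determine whether the language of a certain $1$-counter B\"uchi automaton is Borel \cite{Fi09}. For B\"uchi's problem the dependence starts at $\om_2$. Shelah observed that {\bf ZFC} does not determine the monadic theory of $\om_2$, and conjectured that the theory of all well orders is decidable if ${\bf V=L}$ and there is no weakly compact cardinal \cite[Introduction]{Sh75}. Starting from a weakly compact cardinal, Gurevich, Magidor and Shelah built models in which the theory of $\om_2$ has any prescribed Turing degree \cite{GMS}. Without large cardinals, Lifsches and Shelah forced any given set of integers to be recursive in this theory \cite{LS92}. Later Neeman found automata corresponding to monadic logic over all ordinals \cite{Ne08}.

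The results of \cite{GMS,LS92} give undecidability in forcing extensions built for that purpose. They leave open the possibility that another model, perhaps another forcing extension of ${\bf L}$, has a decidable theory of well orders. We prove here that no such model can be found without large cardinals. Consider the following hypothesis.
\begin{quote}
{\bf (H)} For each integer $m$ there is an infinite cardinal $\nu$ such that $\nu^{\beth_m}=\nu$ and $2^\nu=\nu^+$.
\end{quote}
We prove in {\bf ZFC} that:
\begin{enumerate}[(1)]
\item If {\bf (H)} holds, then the monadic theory of well orders is undecidable.
\item Hence this theory is undecidable if the singular cardinal hypothesis {\bf SCH} holds, if there is no inner model with a measurable cardinal, or if there is a strongly compact cardinal. It remains so in every set generic extension of such a model.
\item If the generalized continuum hypothesis {\bf GCH} holds below $\aleph_\om$, then the monadic theory of $\om_\om$ is undecidable.
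\end{enumerate}
In particular Shelah's conjecture fails. We do not obtain undecidability in {\bf ZFC} alone. The models that escape our theorem are those in which {\bf SCH} fails at \emph{every} singular strong limit cardinal of large enough cofinality.

The main point of the proof is that monadic logic over ordinals can count. We give a single formula which, with parameters depending on an integer $k$, expresses that a set contains a chain of $k+1$ successive stationary reflections. The formula is a form of the pigeonhole principle. Once it is available, finite grids can be interpreted by forcing. The use of Boolean-valued interpretations in monadic theories is due to Shelah and to Gurevich and Shelah, who applied it to the real line \cite{Sh75,GS82,GS84}.

Section 2 contains what we need from monadic logic, and Section 3 what we need about stationary sets. In Section 4 we derive two combinatorial tools from a theorem of Engelking and Kar\l owicz. The main results are proved in Section 5.

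\section{Monadic logic}

Monadic formulas are built from $x<y$, $x=y$ and $x\in X$ by connectives and by quantifiers over elements and over arbitrary subsets. The \emph{monadic theory} of a class of non-zero ordinals is the set of monadic sentences true in $(\alpha,<)$ for every $\alpha$ in the class. The monadic theory of well orders is that of the class of all non-zero ordinals.

Our source of undecidability is the following form of Trakhtenbrot's Theorem.

\begin{thm}[\cite{Tr53}, see \cite{BGG}]\label{trak}
Consider first order sentences without equality, with one binary relation symbol $R$. There is no recursive set which contains all valid sentences and contains no sentence that is false in some finite structure.
\end{thm}

We transfer this result to finite words with a counting predicate.

\begin{defi}
For integers $n,r\geq 2$, let $\mathcal{M}_{n,r}$ be the structure whose elements are the subsets of $\{1,\ldots,n\}$, with the following relations:
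\begin{enumerate}[$-$]
\item the inclusion $a\subseteq b$;
\item $a\prec b$ iff $i<j$ for some $i\in a$ and some $j\in b$;
\item $\Bg(a)$ iff $a$ has at least $r$ elements.
\end{enumerate}
We denote by $\mathcal{L}$ the first order language of these structures, without equality.
\end{defi}

The next lemma is the usual way of folding a word into a grid.

\begin{lem}\label{grid}
There is no recursive set of $\mathcal{L}$-sentences which contains all valid sentences and contains no sentence that is false in some $\mathcal{M}_{r^2,r}$, $r\geq 2$.
\end{lem}

\begin{proof}
In $\mathcal{M}_{r^2,r}$ the singletons are definable and $\prec$ is their usual order. So we may quantify over the elements and the subsets of $\{1,\ldots,r^2\}$. View $(i-1)r+j$ as the cell $(i,j)$ of an $r\times r$ array.

We have $y=x+r$ iff $y$ is the least element such that the interval $[x,y)$ satisfies $\Bg$. Two cells are in the same column iff they belong to the same sets closed under adding and subtracting $r$. If $F$ is the first column, two cells $x\leq y$ are in the same row iff $(x,y]$ does not meet $F$. Given two more sets $\Delta$ and $G$, define $R(x,y)$, for $x,y\in\Delta$, by: some cell of $G$ is in the row of $x$ and in the column of $y$. If $\Delta$ is the diagonal, every binary relation on $\Delta$ arises from some $G$. None of these formulas depends on $r$.

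For a sentence $\sigma$ as in Theorem \ref{trak}, let $\sigma'$ be the $\mathcal{L}$-sentence saying that for all $F,\Delta,G$, if the domain so defined is non-empty, then it satisfies $\sigma$. If $\sigma$ is valid, so is $\sigma'$. Suppose that $\sigma$ is false in a structure with $r$ elements. As $\sigma$ has no equality, we may duplicate an element and assume $r\geq 2$. Then $\sigma'$ is false in $\mathcal{M}_{r^2,r}$. The lemma now follows from Theorem \ref{trak}.
\end{proof}

\section{Stationary sets}

The standard facts used in this section can be found in \cite{Jech}. Let $\lambda$ be a regular uncountable cardinal. All sets of ordinals considered below are subsets of $\lambda$.

Let $\beta\leq\lambda$ have uncountable cofinality. A \emph{club} of $\beta$ is a closed unbounded subset of $\beta$, and a set is \emph{stationary in} $\beta$ if it meets every club of $\beta$. A property holds \emph{almost everywhere} (a.e.) in $\beta$ if it holds on a club of $\beta$. The intersection of fewer than $\cf(\beta)$ clubs is a club. Almost all $\alpha<\beta$ satisfy $\cf(\alpha)<\cf(\beta)$, and for each regular $\kappa<\cf(\beta)$ the ordinals of cofinality $\kappa$ are stationary in $\beta$.

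If $D$ is a club of $\beta$, then $\acc(D)$ denotes the set of limit points of $D$ below $\beta$. It is a club contained in $D$, and $D\cap\alpha$ is a club of $\alpha$ for each $\alpha\in\acc(D)$.

\begin{defi}
The \emph{trace} of a set $X$ is
$$\Tr(X)=\{\beta<\lambda \mid \cf(\beta)>\om \mbox{ and } X \mbox{ is stationary in }\beta\}.$$
A set $Z$ is \emph{flat} if $Z\cap\Tr(Z)=\emptyset$. For sets $P$ and $X$ we put
$$M_P(X)=\bigl(P\cap\Tr(X)\bigr)\setminus\Tr\bigl(P\cap\Tr(X)\bigr).$$
\end{defi}

Thus $M_P(X)$ is the set of points of $P$ at which $X$ first becomes stationary, and it is always flat. All these notions are expressed by monadic formulas. Indeed a limit ordinal has uncountable cofinality iff each of its unbounded subsets has a limit point below it. We shall use the following properties, which are immediate from the remark on $\acc(D)$ and the fact that two clubs meet in a club.
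\begin{enumerate}[(T1)]
\item $\Tr(X\cup Y)=\Tr(X)\cup\Tr(Y)$.
\item If $\Tr(X)$ is stationary in $\beta$, then so is $X$.
\item If $X$ and $Y$ agree a.e.\ in $\beta$, then $\Tr(X)$ and $\Tr(Y)$ agree a.e.\ in $\beta$, and also at the point $\beta$ if $\beta<\lambda$. The same then holds for $M_P(X)$ and $M_P(Y)$.
\end{enumerate}

\begin{defi}
Let $P$ be a set of ordinals of uncountable cofinality. We put $P^0=\lambda$ and $P^{j+1}=P\cap\Tr(P^j)$. We say that $P$ has \emph{height at least $m$} if $P^m$ is stationary in $\lambda$.
\end{defi}

We have $P=P^1\supseteq P^2\supseteq\cdots$ and $M_P(P^j)=P^{j+1}\setminus P^{j+2}$. Hence, for $k\geq 1$,
\begin{equation}\label{layers}
P\setminus P^k=\bigcup_{j<k-1}M_P(P^j).
\end{equation}

We now fix a rapidly increasing sequence of regular cardinals:
$$\kappa_0=\om,\qquad \kappa_{i+1}=(2^{\kappa_i})^+.$$
Notice that $\kappa_i\leq\beth_{2i}$. For $\kappa_k<\lambda$ we put
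$$L_k=\{\alpha<\lambda\mid\cf(\alpha)=\kappa_k\},\qquad Q_k=L_1\cup\cdots\cup L_k.$$
The trace of $L_i$ is the set of ordinals of cofinality greater than $\kappa_i$. Therefore
\begin{equation}\label{level}
M_{Q_k}(L_{j-1})=L_j\qquad(1\leq j\leq k).
\end{equation}

\begin{lem}\label{pigeon}
If $\cf(e)>\kappa_k$ and $Z$ is a union of fewer than $k$ flat sets, then $Q_k\setminus Z$ is stationary in $e$.
\end{lem}

\begin{proof}
Suppose that a club $D_{k+1}$ of $e$ satisfies $D_{k+1}\cap Q_k\subseteq Z$. For $j=k,\ldots,1$, choose $\gamma_j\in\acc(D_{j+1})\cap L_j$. This point belongs to one of the flat sets, which we call $Z_j$. As $Z_j$ is flat, there is a club $D_j\subseteq D_{j+1}$ of $\gamma_j$ which is disjoint from $Z_j$. For $i<j$ we have $\gamma_i\in D_j\cap Z_i$, so $Z_i\neq Z_j$. This gives $k$ different flat sets, a contradiction.
\end{proof}

\section{Guessing and tagging}

Both results of this section come from the following theorem.

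\begin{thm}[Engelking and Kar\l owicz \cite{EK}]\label{ek}
Let $\theta,\mu$ be infinite cardinals with $\mu^\theta=\mu$. Let $|I|\leq 2^\mu$, and let $V_x$, for $x\in I$, be non-empty sets of cardinality at most $\mu$. There is a set $\mathcal{F}\subseteq\prod_{x\in I}V_x$ of cardinality at most $\mu$ such that, for each $J\subseteq I$ with $|J|\leq\theta$, every element of $\prod_{x\in J}V_x$ extends to an element of $\mathcal{F}$.
\end{thm}

Until the end of the proof of Lemma \ref{truth}, we fix an integer $n\geq 2$ and an infinite cardinal $\nu$ such that
$$\nu^{\kappa_{2n}}=\nu,\qquad 2^\nu=\nu^+.$$
We put
$$\lambda=\nu^+,\qquad E=L_n,\qquad U=L_{n+1}\cup\cdots\cup L_{2n},$$
and we let $\Gamma=\{\gamma<\lambda\mid\om<\cf(\gamma)\leq\kappa_{2n}\}$.

The first tool is a guessing principle in which the guess is correct on a whole club of some ordinal. It is related to the squares with diamonds of \cite{ASS}. Its proof adapts the arguments by which Gregory and Shelah derive diamonds from cardinal arithmetic \cite{Gr76,Sh05,Sh10}.

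\begin{defi}
Let $Z$ be a map which associates a subset $Z(\bar Y)$ of $\Gamma$ to each $m$-tuple $\bar Y$ of subsets of $\lambda$. We call $Z$ \emph{local} if, whenever $\bar Y$ and $\bar Y'$ agree a.e.\ in $\gamma\in\Gamma$, we have $\gamma\in Z(\bar Y)$ iff $\gamma\in Z(\bar Y')$.
\end{defi}

\begin{Pro}\label{guess}
Let $Z$ be local and let $S\subseteq\Gamma$ be stationary in $\lambda$. There is a set $C$ such that, for every $\bar Y$, there is $\delta\in S$ such that $C$ and $Z(\bar Y)$ agree a.e.\ in $\delta$.
\end{Pro}

\begin{proof}
Put $\theta=\kappa_{2n}$. We identify an $m$-tuple of sets with its characteristic function, which takes values in $\{0,1\}^m$. Since $2^\nu=\lambda$, we can list all functions from $\nu$ to $\{0,1\}^m$ as $a_\xi$, $\xi<\lambda$, with repetitions allowed.

For $\gamma\in\Gamma$, fix a club $K_\gamma$ of $\gamma$ of cardinality at most $\theta$. Let $V_\gamma$ be the set of functions from $K_\gamma$ to $\gamma$, so that $|V_\gamma|\leq\nu^\theta=\nu$. For $u\in V_\gamma$ and $i<\nu$, let $\bar Y(u,i)$ be the tuple of subsets of $K_\gamma$ whose value at $\alpha\in K_\gamma$ is $a_{u(\alpha)}(i)$. Let $\{f_i\mid i<\nu\}\subseteq\prod_{\gamma\in\Gamma}V_\gamma$ be given by Theorem \ref{ek}, and put
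$$C_i=\{\gamma\in\Gamma\mid\gamma\in Z(\bar Y(f_i(\gamma),i))\}.$$

Suppose that no $C_i$ is as required, and choose a counterexample $\bar Y^i$ for each $i<\nu$. For $\alpha<\lambda$ choose $h(\alpha)<\lambda$ such that $a_{h(\alpha)}(i)=\bar Y^i(\alpha)$ for all $i<\nu$. Let $D$ be a club of $\lambda$ whose elements are closed under $h$. Take $\delta\in S\cap\acc(D)$, and a club $K\subseteq D$ of $\delta$ with $|K|\leq\theta$.

For $\gamma\in K\cap\Gamma$ the restriction of $h$ to $K_\gamma$ belongs to $V_\gamma$. So there is a single $i<\nu$ such that $f_i(\gamma)$ is this restriction for all $\gamma\in K\cap\Gamma$. For these $\gamma$, the tuples $\bar Y(f_i(\gamma),i)$ and $\bar Y^i$ agree on $K_\gamma$. By locality, $C_i$ and $Z(\bar Y^i)$ agree on $K\cap\Gamma$, hence on $K$. This contradicts the choice of $\bar Y^i$.
\end{proof}

The second tool lets the points at the bottom of a chain of reflections carry ordinals that were chosen higher up in the chain. A \emph{tag} is a function $g:\lambda\to\lambda$ such that $g(\alpha)\leq\alpha$ for all $\alpha$. We fix a set $P\subseteq U$.

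\begin{defi}
Let $g_1,g_2,\ldots$ be tags. An ordinal $\beta<\lambda$ is \emph{$0$-good} if $\beta\in E$. For $j\geq 1$, it is \emph{$j$-good} if $\beta\in P$ and, for almost all $\eta<\beta$, the set
$$\{\beta'<\beta\mid\beta'\mbox{ is $(j-1)$-good and } g_j=\eta \mbox{ a.e.\ in }\beta'\}$$
is stationary in $\beta$.
\end{defi}

Being $j$-good depends only on $g_1,\ldots,g_j$. It also depends only on what happens inside a club, in the following sense.

\begin{lem}\label{transfer}
Let $\beta$ be $j$-good for $g_1,\ldots,g_j$ and let $D$ be a club of $\beta$. Let $g'_1,\ldots,g'_j$ be tags such that $g'_i(\alpha)=g_i(\alpha)$ whenever $\alpha\in D$ and $g_i(\alpha)\in D$. Then $\beta$ is $j$-good for $g'_1,\ldots,g'_j$.
\end{lem}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. In the definition we may restrict $\eta$ to $D$ and $\beta'$ to $\acc(D)$. For such $\eta$ and $\beta'$, if $g_j=\eta$ a.e.\ in $\beta'$ then $g'_j=\eta$ a.e.\ in $\beta'$. The induction hypothesis applies to $\beta'$ with the club $D\cap\beta'$.
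\end{proof}

\begin{lem}\label{glue}
Let $\theta,\mu$ be infinite cardinals with $\mu^\theta=\mu$, and let $\beta\leq\lambda$ have cofinality $\mu^+$. Let $A\subseteq\beta$ be stationary in $\beta$. Assume that each element of $A$ has cofinality at most $\theta$ and is $j$-good for some sequence of tags. Then there are tags $g_1,\ldots,g_{j+1}$ such that, for almost all $\eta<\beta$, stationarily many $\beta'<\beta$ are $j$-good for these tags and satisfy $g_{j+1}=\eta$ a.e.\ in $\beta'$.
\end{lem}

\begin{proof}
Let $D$ be a club of $\beta$ of order type $\mu^+$. For $\alpha\in D$ let $V_\alpha$ be the set of $(j+1)$-tuples of elements of $D\cap(\alpha+1)$, so that $|V_\alpha|\leq\mu$. Let $\mathcal{F}\subseteq\prod_{\alpha\in D}V_\alpha$ be given by Theorem \ref{ek}. We view each $f\in\mathcal{F}$ as a sequence of tags $f_1,\ldots,f_{j+1}$, equal to $0$ outside $D$. Say that $f$ \emph{serves} the pair $(\eta,\beta')$ if $\beta'$ is $j$-good for $f_1,\ldots,f_j$ and $f_{j+1}=\eta$ a.e.\ in $\beta'$.

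Let $\eta\in D$ and $\beta'\in A\cap\acc(D)$ with $\eta<\beta'$. We claim that some $f\in\mathcal{F}$ serves $(\eta,\beta')$. Take tags $h_1,\ldots,h_j$ for which $\beta'$ is $j$-good, and a club $K\subseteq D\setminus\eta$ of $\beta'$ with $|K|\leq\theta$. There is $f\in\mathcal{F}$ such that, for all $\alpha\in K$, we have $f_{j+1}(\alpha)=\eta$ and, for $i\leq j$,
$$f_i(\alpha)=\begin{cases}h_i(\alpha)&\mbox{if }h_i(\alpha)\in D,\\ \eta&\mbox{otherwise.}\end{cases}$$
The claim follows from Lemma \ref{transfer} applied with the club $K$.

Since $|\mathcal{F}|<\cf(\beta)$, for each $\eta\in D$ some member of $\mathcal{F}$ serves $(\eta,\beta')$ for stationarily many $\beta'<\beta$. Hence a single $f\in\mathcal{F}$ does so for all $\eta$ in a set $H\subseteq D$ of cardinality $\mu^+$. Let $\pi$ be the increasing bijection from $H$ onto $D$. It satisfies $\pi(\eta)\leq\eta$. Put $g_i=f_i$ for $i\leq j$. Put $g_{j+1}(\alpha)=\pi(f_{j+1}(\alpha))$ if $f_{j+1}(\alpha)\in H$, and $g_{j+1}(\alpha)=0$ otherwise. These tags satisfy the conclusion for every $\eta\in D$.
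\end{proof}

\begin{Pro}\label{tags}
If $P\subseteq U$ has height at least $m\geq 1$, then there are tags for which the set of $m$-good ordinals is stationary in $\lambda$.
\end{Pro}

\begin{proof}
We first show, by induction on $j\geq 0$, that each $\beta\in P^{j+1}$ is $(j+1)$-good for some tags. Let $\cf(\beta)=\kappa_{i+1}$, where $i\geq n$. If $j=0$, put $A=E\cap\beta$. Otherwise let $A$ be the set of elements of $P^j\cap\beta$ of cofinality less than $\cf(\beta)$. In both cases $A$ is stationary in $\beta$, and its elements have cofinality at most $\kappa_i$ and are $j$-good for some tags. Lemma \ref{glue}, with $\theta=\kappa_i$ and $\mu=2^{\kappa_i}$, gives tags for which $\beta$ is $(j+1)$-good.

To conclude, we apply Lemma \ref{glue} with $\beta=\lambda$, $\theta=\kappa_{2n}$, $\mu=\nu$, $j=m$ and $A=P^m$.
\end{proof}

\section{Undecidability of the theory of well orders}

We can now give the formula that counts.

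\begin{defi}
Let $\Phi(P,Q,E)$ be the monadic formula expressing the following. There is a set $S\subseteq P$, stationary in the whole order, such that for every $C\subseteq Q$ there is $W\subseteq P$ satisfying:
\begin{enumerate}[(A)]
\item $S\subseteq\Tr(W)\cup\Tr\bigl(E\setminus\Tr(C)\bigr)$;
\item for every $X$ there is $Y$ such that $W\cap M_P(X)\subseteq\Tr\bigl(C\cap M_Q(Y)\bigr)$.
\end{enumerate}
\end{defi}

Informally, (B) associates a flat part of $Q$ to each flat part $M_P(X)$ of $P$, in such a way that $W$ avoids the latter wherever $C$ avoids the former. Condition (A) says that $W$ is large wherever $C$ is large. Together they prevent $P$ from being covered by fewer flat sets than $Q$.

\begin{thm}\label{count}
Let $1\leq k<n$ and $P\subseteq U$. Then $(\lambda,<)$ satisfies $\Phi(P,Q_k,E)$ if and only if $P$ has height at least $k+1$.
\end{thm}

\begin{proof}
We write $Q$ for $Q_k$.

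\medskip\noindent
(1) Assume first that $P^{k+1}$ is not stationary in $\lambda$, and suppose that a set $S$ witnesses $\Phi(P,Q,E)$. The set $S\setminus P^{k+1}$ is stationary. By (T3), the map
$$Z(Y_0,\ldots,Y_{k-2})=Q\setminus\bigcup_{j<k-1}M_Q(Y_j)$$
is local. Let $C$ be given by Proposition \ref{guess} for $Z$ and $S\setminus P^{k+1}$. Replacing $C$ by $C\cap Q$, we may assume $C\subseteq Q$. Let $W\subseteq P$ satisfy (A) and (B). By (B), choose sets $Y_j$, for $j<k-1$, such that
\begin{equation}\label{bets}
W\cap M_P(P^j)\subseteq\Tr\bigl(C\cap M_Q(Y_j)\bigr).
\end{equation}
By the choice of $C$, there are $\delta\in S\setminus P^{k+1}$ and a club $D$ of $\delta$ on which $C$ agrees with $Z(\bar Y)$. Since $\delta\in P\setminus P^{k+1}$, we may also assume $D\cap P^k=\emptyset$.

By Lemma \ref{pigeon}, $Z(\bar Y)$ is stationary in each $e\in E$. Hence $C$ is stationary in each $e\in E\cap\acc(D)$, so that $\delta\notin\Tr(E\setminus\Tr(C))$. By (A), $W$ is stationary in $\delta$, and we can pick $\beta\in W\cap\acc(D)$. Then $\beta\in P\setminus P^k$, so by (\ref{layers}) we have $\beta\in M_P(P^j)$ for some $j<k-1$. By (\ref{bets}), the set $C\cap M_Q(Y_j)$ meets the club $D\cap\beta$. But on $D$ the set $C$ agrees with $Z(\bar Y)$, which is disjoint from $M_Q(Y_j)$. This is a contradiction.

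\medskip\noindent
(2) Assume now that $P^{k+1}$ is stationary in $\lambda$. By Proposition \ref{tags}, fix tags $g_1,\ldots,g_{k+1}$ for which the set $S$ of $(k+1)$-good ordinals is stationary. We have $S\subseteq P$. For each set $X$ we define
$$\widehat X=\bigcup_{j=1}^{k}\{\alpha\in L_{j-1}\mid j\mbox{ is the least index such that }g_j(\alpha)\in X\}.$$
Given $C\subseteq Q$, let $W$ be the set of all $\beta\in P$ such that, for every $X$,
$$\beta\in M_P(X)\ \Longrightarrow\ \beta\in\Tr\bigl(C\cap M_Q(\widehat X)\bigr).$$
Then (B) holds with $Y=\widehat X$.

Suppose that (A) fails at some $\delta\in S$. Then there is a club $D_{k+1}$ of $\delta$ which is disjoint from $W$ and from $E\setminus\Tr(C)$. As $\delta$ is $(k+1)$-good, there is a $k$-good ordinal $\beta_k\in\acc(D_{k+1})$.

For $j=k,\ldots,1$ we now choose a set $X_j$, a club $D_j$ of $\beta_j$, an ordinal $\eta_j$, and a $(j-1)$-good ordinal $\beta_{j-1}\in\acc(D_j)$ such that $g_j=\eta_j$ a.e.\ in $\beta_{j-1}$. The clubs will satisfy $D_j\subseteq D_{j+1}$.

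Suppose that $\beta_j$ has been chosen. It belongs to $P\cap D_{k+1}$, hence to $P\setminus W$. So there is a set $X_j$ such that $\beta_j\in M_P(X_j)$ and $C\cap M_Q(\widehat{X_j})$ is not stationary in $\beta_j$. We choose a club $D_j\subseteq D_{j+1}$ of $\beta_j$ such that:
\begin{enumerate}[(a)]
\item $D_j$ is disjoint from $C\cap M_Q(\widehat{X_j})$;
\item $D_j$ is disjoint from $P\cap\Tr(X_j)$;
\item if $j<k$, then $g_{j+1}=\eta_{j+1}$ on $D_j$.
\end{enumerate}
Condition (b) can be met because $\beta_j\in M_P(X_j)$, which also shows that $X_j$ is stationary in $\beta_j$. For $j<i\leq k$ we have $\beta_j\in D_i\cap P$, so by (b) for $D_i$ the set $X_i$ is not stationary in $\beta_j$. Thus $X_j\setminus\bigcup_{i>j}X_i$ is stationary in $\beta_j$. Since $\beta_j$ is $j$-good, we can choose
\begin{equation}\label{eta}
\eta_j\in X_j\setminus\bigcup_{j<i\leq k}X_i
\end{equation}
and a $(j-1)$-good ordinal $\beta_{j-1}\in\acc(D_j)$ such that $g_j=\eta_j$ a.e.\ in $\beta_{j-1}$. This completes the construction.

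Put $e=\beta_0$. Then $e\in E$, and $D_j\cap e$ is a club of $e$ for each $j$. By (c) and the choice of $\beta_0$, we have $g_j=\eta_j$ a.e.\ in $e$ for all $j\leq k$.

Fix $j$ with $1\leq j\leq k$. By (\ref{eta}), $\eta_j\in X_j$, and $\eta_i\notin X_j$ for $i<j$. So $\widehat{X_j}$ agrees with $L_{j-1}$ a.e.\ in $e$. By (T3) and (\ref{level}), $M_Q(\widehat{X_j})$ agrees with $L_j$ a.e.\ in $e$. By (a), $C\cap L_j$ is not stationary in $e$.

Since $C\subseteq L_1\cup\cdots\cup L_k$, it follows that $e\in E\setminus\Tr(C)$. But $e\in D_{k+1}$, which is disjoint from this set. This contradiction proves (A).
\end{proof}

We now use Theorem \ref{count} to interpret $\mathcal{M}_{n,r}$. The idea is to force with the sets of full height. The translation is defined for arbitrary parameters $U,E,Q,Q'$ in an arbitrary ordinal.

\begin{defi}
A \emph{condition} is a set $B\subseteq U$ satisfying $\Phi(B,Q,E)$. Conditions are ordered by inclusion. To each atomic $\mathcal{L}$-formula $\varphi$ we associate a monadic formula $\varphi_B$:
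\begin{enumerate}[$-$]
\item $(X\subseteq Y)_B$ is $B\cap X\subseteq Y$;
\item $(X\prec Y)_B$ is $B\cap Y\cap\Tr(B\cap X)\neq\emptyset$;
\item $\Bg(X)_B$ is $\Phi(B\cap X,Q',E)$.
\end{enumerate}
We define $B\Vdash\varphi$ by induction on $\varphi$. Here $B',B'',B'''$ range over conditions.
\begin{enumerate}[$-$]
\item For atomic $\varphi$, $B\Vdash\varphi$ iff $\forall B'\subseteq B\ \exists B''\subseteq B'\ \forall B'''\subseteq B''\ \varphi_{B'''}$.
\item $B\Vdash\varphi\wedge\psi$ iff $B\Vdash\varphi$ and $B\Vdash\psi$.
\item $B\Vdash\neg\varphi$ iff no $B'\subseteq B$ satisfies $B'\Vdash\varphi$.
\item $B\Vdash\forall X\varphi$ iff $B\Vdash\varphi$ for every set $X$.
\end{enumerate}
For an $\mathcal{L}$-sentence $\tau$, let $\tau^\star$ be the monadic sentence saying that, for all $U,E,Q,Q'$, every condition forces $\tau$.
\end{defi}

The map $\tau\mapsto\tau^\star$ is recursive. Whatever the parameters are, the set of conditions forcing $\varphi$ is a regular open subset of the set of conditions. The clauses above compute the truth value of $\varphi$ in a Boolean-valued structure, and valid sentences have value $1$ in every such structure. Hence:
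\begin{equation}\label{sound}
\mbox{if $\tau$ is valid, then $\tau^\star$ is true in every non-zero ordinal.}
\end{equation}

\begin{lem}\label{truth}
Let $2\leq r\leq n$. If $\tau$ is false in $\mathcal{M}_{n,r}$, then $\tau^\star$ is false in $(\lambda,<)$.
\end{lem}

\begin{proof}
We take $U$ and $E$ as in Section 4, $Q=Q_{n-1}$ and $Q'=Q_{r-1}$. By Theorem \ref{count}, the conditions are the subsets of $U$ of height at least $n$. Moreover, for a condition $B$, the formula $\Bg(X)_B$ says that $B\cap X$ has height at least $r$.

For $B\subseteq U$ put $[B]_0=\lambda$ and $[B]_i=B\cap L_{n+i}\cap\Tr([B]_{i-1})$ for $1\leq i\leq n$. Recall that almost all ordinals below $\beta$ have smaller cofinality than $\beta$. So an induction on $i\geq 1$ shows that $B^i\subseteq L_{n+i}\cup\cdots\cup L_{2n}$ and $B^i\cap L_{n+i}=[B]_i$. Thus $B$ is a condition iff $[B]_n$ is stationary. In particular $U$ is a condition.

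For $a\subseteq\{1,\ldots,n\}$ put $U_a=\bigcup_{i\in a}L_{n+i}$. We say that a condition $B$ \emph{decides $X$ as $a$} if $B\cap X=B\cap U_a$. This property passes to smaller conditions.

\medskip\noindent
\emph{Claim 1. Every condition $B$ contains a condition which decides $X$.}

Let $B_a=\{\beta\in B\mid\beta\in X\leftrightarrow\beta\in U_a\}$. The set $[B_a]_i$ depends only on $a\cap\{1,\ldots,i\}$. Using (T1) and induction on $i$, we get $[B]_i=\bigcup_a[B_a]_i$. So $[B_a]_n$ is stationary for some $a$, and this $B_a$ is a condition deciding $X$ as $a$.

\medskip\noindent
\emph{Claim 2. If $B$ decides $X$ as $a$ and $Y$ as $b$, and $\varphi$ is atomic, then $\varphi(X,Y)_B$ holds iff $\mathcal{M}_{n,r}\models\varphi(a,b)$.}

By (T2), each $[B]_i$ is stationary in $\lambda$, and $[B]_j\subseteq\Tr([B]_i)$ for $i<j$. In particular $B$ meets every $L_{n+i}$, $1\leq i\leq n$, which settles the case of $\subseteq$.

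If $i\in a$, $j\in b$ and $i<j$, then the non-empty set $[B]_j$ is contained in $B\cap Y\cap\Tr(B\cap X)$. Conversely, if $\beta$ belongs to this last set, then some element of $B\cap X$ has smaller cofinality than $\beta$, so $a\prec b$.

Finally let $a=\{i_1<\cdots<i_m\}$. By induction on $s$ we have $[B]_{i_s}\subseteq(B\cap X)^s$. On the other hand $(B\cap X)^{m+1}$ is empty, because only $m$ cofinalities occur in $B\cap X$. So $B\cap X$ has height at least $r$ iff $m\geq r$. This proves Claim 2.

\medskip
We now show, by induction on $\varphi$, that if $B$ decides the sets $\bar X$ as $\bar a$, then
$$B\Vdash\varphi(\bar X)\quad\mbox{iff}\quad\mathcal{M}_{n,r}\models\varphi(\bar a).$$
The atomic case follows from Claim 2. The cases of $\wedge$ and $\neg$ are immediate, since smaller conditions decide $\bar X$ in the same way.

Suppose that $B\Vdash\forall Y\varphi(\bar X,Y)$. Taking $Y=U_b$, we see that $\varphi(\bar a,b)$ holds for every $b$. Conversely, suppose that $\varphi(\bar a,b)$ holds for every $b$, and let $Y$ be any set. By Claim 1 and the induction hypothesis, the conditions forcing $\varphi(\bar X,Y)$ are dense below $B$. They form a regular open set, so $B\Vdash\varphi(\bar X,Y)$.

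In particular, if $\tau$ is false in $\mathcal{M}_{n,r}$, then the condition $U$ does not force $\tau$.
\end{proof}

This gives our main result.

\begin{thm}\label{main}
{\rm({\bf ZFC})} Let $\mathcal{K}$ be a class of non-zero ordinals. Assume that, for each integer $m$, the class $\mathcal{K}$ contains $\nu^+$ for some infinite cardinal $\nu$ with $\nu^{\beth_m}=\nu$ and $2^\nu=\nu^+$. Then the monadic theory of $\mathcal{K}$ is undecidable.

In particular, {\bf (H)} implies that the monadic theory of well orders is undecidable.
\end{thm}

\begin{proof}
Let $T$ be the set of $\mathcal{L}$-sentences $\tau$ such that $\tau^\star$ belongs to the monadic theory of $\mathcal{K}$. By (\ref{sound}), $T$ contains all valid sentences.

Suppose that $\tau$ is false in $\mathcal{M}_{n,r}$, where $n=r^2$ and $r\geq 2$. Since $\kappa_{2n}\leq\beth_{4n}$, the class $\mathcal{K}$ contains a cardinal $\lambda=\nu^+$ as in Section 4. By Lemma \ref{truth}, $\tau\notin T$.

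By Lemma \ref{grid}, $T$ is not recursive. So the monadic theory of $\mathcal{K}$ is not recursive either.
\end{proof}

Recall that {\bf SCH} implies $2^\mu=\mu^+$ for every singular strong limit cardinal $\mu$.

\begin{cor}\label{strength}
{\rm({\bf ZFC})} If the monadic theory of well orders is decidable, then there is an integer $m$ such that $2^\mu>\mu^+$ for every singular strong limit cardinal $\mu$ of cofinality greater than $\beth_m$. In particular there is an inner model with a measurable cardinal.
\end{cor}

\begin{proof}
By Theorem \ref{main}, {\bf (H)} fails for some $m$. A strong limit cardinal $\mu$ of cofinality greater than $\beth_m$ satisfies $\mu^{\beth_m}=\mu$, so $2^\mu>\mu^+$. Thus {\bf SCH} fails. By the covering theorem of Dodd and Jensen \cite{DJ}, the failure of {\bf SCH} gives an inner model with a measurable cardinal.
\end{proof}

\begin{cor}
The monadic theory of well orders is undecidable in every model of {\bf ZFC} which satisfies one of the following statements, and in every set generic extension of such a model.
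\begin{enumerate}[\em(1)]
\item {\bf SCH} holds, for instance because {\bf GCH} holds.
\item There is no inner model with a measurable cardinal.
\item There is a strongly compact cardinal.
\item The proper forcing axiom holds.
\end{enumerate}
\end{cor}

\begin{proof}
In each case $2^\mu=\mu^+$ for all sufficiently large singular strong limit cardinals $\mu$. This is due to Dodd and Jensen \cite{DJ} for (2), to Solovay \cite{So74} for (3), and to Viale \cite{Vi06} for (4). A forcing of cardinality less than $\mu$ preserves this equality and does not change which large cardinals are singular strong limits. So Corollary \ref{strength} applies in the model and in its set generic extensions.
\end{proof}

\begin{cor}
If $2^{\aleph_m}=\aleph_{m+1}$ for every integer $m$, then the monadic theory of the class $\{\om_m\mid m<\om\}$ and the monadic theory of the ordinal $\om_\om$ are undecidable.
\end{cor}

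\begin{proof}
We have $\beth_m=\aleph_m$, and $\nu=\aleph_{m+1}$ satisfies $\nu^{\beth_m}=\nu$ and $2^\nu=\nu^+$. So Theorem \ref{main} applies to $\{\om_m\mid m<\om\}$, and also to $\{\alpha\mid 0<\alpha<\om_\om\}$. The theory of the latter class reduces to that of $\om_\om$, by relativizing sentences to proper initial segments.
\end{proof}

\section{Concluding remarks}

The theory of $\om_2$ can be made decidable or undecidable by forcing \cite{GMS}. We have seen that the theory of all well orders behaves differently: a single suitable instance of {\bf GCH} makes it undecidable, and no set forcing over a model of {\bf SCH} can change this. In terms of automata, under {\bf (H)} there is no class of automata on transfinite words into which monadic formulas can be effectively translated and whose emptiness problem is decidable.

By Corollary \ref{strength}, the consistency of a positive answer to B\"uchi's problem cannot be derived from the consistency of {\bf ZFC} alone, unless {\bf ZFC} is inconsistent. By Gitik's theorem on the failure of {\bf SCH} \cite{Gi91}, it requires at least the consistency of a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$.

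The hypothesis {\bf (H)} is not a theorem of {\bf ZFC}, granting large cardinals, since Foreman and Woodin showed that {\bf GCH} may fail everywhere \cite{FW}. We used the equality $2^\nu=\nu^+$ only in the proof of Proposition \ref{guess}. Whether the monadic theory of well orders is undecidable in {\bf ZFC} alone remains open. To prove it, it would suffice to find in {\bf ZFC}, for each $n$, a cardinal $\nu=\nu^{\kappa_{2n}}$ such that the conclusion of Proposition \ref{guess} holds at $\nu^+$.

\end{document}
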